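# Maximal $L^q$-regularity for nonlinear gradient flows and the evolutionary $p$-Laplace equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of $u_t-\Delta_pu=f$ with zero initial and boundary data satisfy $\|u_t\|_{L^q}\le C_q\|f\|_{L^q}$ for all $1<p,q<\infty$. The constant is explicit and does not depend on $p$, the dimension or the domain. At $q=1$ a weak-type inequality holds with constant one. The same estimates hold for the gradient flow of every nonlinear Dirichlet form and, in $L^q(0,T;H)$, for the gradient flow of every lower semicontinuous convex functional on a Hilbert space $H$. This extends Brezis's $L^2$ theorem to all exponents. We also prove interior estimates. They show that the time derivative in the $p$-parabolic obstacle problem with a $C^2$ obstacle lies in $L^q_{\rm loc}$ for every $q<\infty$, whenever $p>2n/(n+2)$.

## 1. Introduction and results

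### 1.1. The question and previous results

Consider
$$u_t-\Delta_pu=f,\qquad \Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u).\tag{1.1}$$
The problem of *maximal regularity* asks whether $f\in L^q$ forces each of $u_t$ and $\Delta_pu$ to belong to $L^q$.

For linear equations this is classical. De Simon [dS] proved maximal regularity in $L^q(0,T;H)$ for analytic semigroups on Hilbert spaces. Lamberton [La] proved it in Lebesgue spaces for symmetric Markov semigroups.

For nonlinear equations the main results are the following.

* Brezis [Br] proved maximal regularity for convex gradient flows when $q=2$; see also [AH]. For (1.1) with $q=2$, Cianchi and Maz'ya [CM] also obtained the Sobolev regularity of $|\nabla u|^{p-2}\nabla u$.
* For other exponents there is a Calderón–Zygmund theory for the spatial gradient, due to Acerbi and Mingione [AM]. Goffi and Leonori [GL] obtained gradient bounds and weighted $L^2$ second-order bounds from $f\in L^q$, $q>2$.
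* Stronger estimates for $u_t$ are known when $f$ vanishes or has some regularity in time [BC, FS]. In particular, Lee, Lian, Yun and Zhang [LLYZ] proved that $u_t$ is locally bounded when $f=0$ and $p>2$. See [L2] for $p<2$.
* For the obstacle problem, where $f$ is in general discontinuous across the free boundary, Lindqvist [L1] proved $u_t\in L^{p/(p-1)}_{\rm loc}$ for $p\ge2$. He expected $u_t\in L^2_{\rm loc}$ and an extension to $p>2n/(n+2)$.

To my knowledge, maximal regularity for (1.1) with $p\neq2$ was not known for any $q\ne2$. We prove it for all $1<q<\infty$.

### 1.2. The abstract theorem

Let $(X,\mu)$ be a $\sigma$-finite measure space. Let $K$ be a separable real Hilbert space with product $\xi\cdot\eta$ and norm $|\xi|$. The reader interested only in (1.1) may take $K=\mathbb R$.

Put $H=L^2(X;K)$, with product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$. Put $Q=X\times(0,T)$, and write $\|\cdot\|_q$ for the norm of $L^q(Q;K)$. For $k>0$ let
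$$P_k\xi=\xi\min\{1,k/|\xi|\}$$
be the truncation at height $k$, applied pointwise to functions.

Let $\mathcal E:H\to(-\infty,\infty]$ be proper, convex and lower semicontinuous, with domain $D(\mathcal E)$ and subdifferential $A=\partial\mathcal E$. Our only structural assumption is
$$\mathcal E\big(u-P_k(u-v)\big)+\mathcal E\big(v+P_k(u-v)\big)\le\mathcal E(u)+\mathcal E(v)\qquad(u,v\in H,\ k>0).\tag{M}$$
For $K=\mathbb R$ this is one of the two inequalities characterizing nonlinear Dirichlet forms [BP, CG, BH].

Given $f\in L^2(0,T;H)$, a *strong solution* of $u'+Au\ni f$ is a function $u\in H^1(0,T;H)$ such that
$$a(t):=f(t)-u'(t)\in Au(t)\quad\text{for a.e. }t.$$
We use two facts from [Br, Théorème 3.6 and Lemme 3.3]. Each initial value in $D(\mathcal E)$ gives a unique strong solution. Along a strong solution, $\mathcal E(u(t))$ is absolutely continuous and
$$\tfrac{d}{dt}\mathcal E(u)=\langle a,u'\rangle\quad\text{a.e.}\tag{1.2}$$

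**Theorem 1.** *Assume (M). Let $u$ be a strong solution and let $a_0\in Au(0)$. Then for $1<q<\infty$,*
$$\|u'\|_q\le C_q\|f-a_0\|_q,\qquad C_q=\begin{cases}(q-1)^{-1/q},&1<q\le2,\\ 2q,&q>2.\end{cases}\tag{1.3}$$
*Moreover, for every $\lambda>0$,*
$$\lambda\,(\mu\otimes dt)\{|u'|>\lambda\}\le\|f-a_0\|_1.\tag{1.4}$$

The assumption $f\in L^2$ is only qualitative. By weak lower semicontinuity, (1.3) passes to semigroup solutions with $f\in L^q$, which are limits of strong solutions.

**Example (a): arbitrary convex functionals.** Let $X$ be a single point, so that $H=K$. Then $P_k(u-v)=\theta(u-v)$ for some $\theta\in[0,1]$, and (M) follows from convexity. Hence every proper, convex, lower semicontinuous functional on a separable Hilbert space satisfies
$$\|u'\|_{L^q(0,T;H)}\le C_q\|f-a_0\|_{L^q(0,T;H)},\qquad 1<q<\infty.$$

**Example (b): equations of $p$-Laplace type.** Let $\Omega\subset\mathbb R^n$ be bounded and open, let $\Omega_T=\Omega\times(0,T)$, and let $1<p<\infty$. Let $F(x,\xi)$ be measurable in $x$, convex and $C^1$ in $\xi$, and satisfy
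$$\Lambda^{-1}|\xi|^p\le F(x,\xi)\le\Lambda|\xi|^p.\tag{1.5}$$
Set $\mathcal E(u)=\int_\Omega F(x,\nabla u)\,dx$ on $W^{1,p}_0\cap L^2$, and $\mathcal E=\infty$ elsewhere in $L^2(\Omega)$. At almost every point, the gradients of the two functions on the left of (M) are $\nabla u$ and $\nabla v$ in some order. So (M) holds. In particular, the solution of (1.1) with zero initial and boundary values satisfies
$$\|u_t\|_{L^q(\Omega_T)}+\|\Delta_pu\|_{L^q(\Omega_T)}\le(2C_q+1)\|f\|_{L^q(\Omega_T)}.$$
No regularity of $\partial\Omega$ is needed.

**Example (c): further flows.** Let $K=\mathbb R$. By convexity, (M) holds for $\int G(x,u(x))\,d\mu$ and for $\iint G(x,y,u(x)-u(y))\,d\mu\,d\mu$ whenever $G\ge0$ is convex in its last variable. Condition (M) is also preserved by sums and by lower semicontinuous relaxation. Thus Theorem 1 covers fractional and graph $p$-Laplacians and the total variation flow.

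### 1.3. Interior estimates

Let $F$ be as in Example (b). A *weak solution* of
$$u_t-\operatorname{div}V=f,\qquad V=F_\xi(x,\nabla u),\tag{1.6}$$
with $f\in L^1_{\rm loc}(\Omega_T)$ is a distributional solution in $C((0,T);L^2_{\rm loc})\cap L^p_{\rm loc}(0,T;W^{1,p}_{\rm loc})$.

**Theorem 2.** *Let $1<p,q<\infty$ and let $u$ be a weak solution of (1.6). Consider cylinders over concentric balls,*
$$Q_1=B_R\times(t_0-\tau,t_0),\qquad Q_2=B_{2R}\times(t_0-2\tau,t_0)\Subset\Omega_T.$$
*If $u,V,f\in L^q(Q_2)$, then $u_t\in L^q(Q_1)$ and*
$$\|u_t\|_{L^q(Q_1)}\le c\Big(\|f\|_{L^q(Q_2)}+R^{-1}\|V\|_{L^q(Q_2)}+\tau^{-1}\|u\|_{L^q(Q_2)}\Big),$$
*where $c$ depends only on $q$.*

For the $p$-Laplacian, the assumptions on $u$ and $V$ can be removed.

**Theorem 3.** *Let $n\ge2$, $p>2n/(n+2)$ and $1<q<\infty$. If $u$ is a weak solution of (1.1) and $f\in L^q_{\rm loc}(\Omega_T)$, then $u_t$ and $\Delta_pu$ belong to $L^q_{\rm loc}(\Omega_T)$.*

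Almost every time slice of $u$ therefore solves a $p$-Poisson equation with $L^q_{\rm loc}$ data. The elliptic theory, including recent second-order results such as [NCZ], can then be applied slice by slice.

### 1.4. The obstacle problem

Let $n\ge2$, $p>2n/(n+2)$, $p'=p/(p-1)$ and $\mathcal V=L^p(0,T;W_0^{1,p}(\Omega))$. Assume
$$\psi\in L^p(0,T;W^{1,p}(\Omega))\cap C([0,T];L^2(\Omega)),\qquad\psi_t-\Delta_p\psi\in L^{p'}(\Omega_T).$$
A function $u\in(\psi+\mathcal V)\cap C([0,T];L^2(\Omega))$ with $u\ge\psi$ *solves the obstacle problem* if
$$\iint_{\Omega_T}|\nabla u|^{p-2}\nabla u\cdot\nabla(\phi-u)+\langle\phi_t,\phi-u\rangle_{\mathcal V',\mathcal V}\ge\frac12\int_\Omega|\phi(T)-u(T)|^2\tag{1.7}$$
for all $\phi\in\psi+\mathcal V$ with $\phi\ge\psi$, $\phi_t\in\mathcal V'$ and $\phi(0)=\psi(0)$. This is the inequality of [L1], with test functions taken in the energy class.

**Theorem 4.** *Let $u$ solve the obstacle problem and let $1<q<\infty$. If $(\psi_t-\Delta_p\psi)_+\in L^q_{\rm loc}(\Omega_T)$, then $u_t$ and $\Delta_pu$ belong to $L^q_{\rm loc}(\Omega_T)$.*

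If $\psi_t-\Delta_p\psi$ is locally bounded above, this gives every finite $q$. That is the case for $C^2$ obstacles when $p\ge2$. When $p<2$ the conditions on $\Delta_p\psi$ are an additional requirement at critical points of $\psi$, and the last sentence of the abstract is to be read with this requirement.

The standing assumptions of [L1] are $p\ge2$ and $\psi\in C(\overline{\Omega_T})\cap W^{2,p}(\Omega_T)$. Under them, the Gagliardo–Nirenberg inequality gives $\nabla\psi\in L^{2p}_{\rm loc}$, and hence $\Delta_p\psi\in L^2_{\rm loc}$. So Theorem 4 contains the $L^2$ statement expected there.

### 1.5. The method

Because the equation is nonlinear, one cannot split $f$ and add the solutions. Testing with $|u'|^{q-2}u'$ gives a diffusion term with no sign. Instead we let a function $v$ follow $u$ at bounded speed:
$$v'\in\lambda\operatorname{sign}(u-v).$$
Condition (M) gives $\frac d{dt}\mathcal E(v)\le\langle a,v'\rangle$. So $v'$ is a truncation of $u'$ that still satisfies one half of the chain rule (1.2). Run forward in time, it controls $u'$ below the level $\lambda$. Run backward in time, it controls $u'$ above that level.

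The construction is related to F. Riesz's rising sun lemma and to Lipschitz truncation. Elliptic decompositions with a similar sign nonlinearity go back to Brezis and Strauss [BS]. Ouyang, Spector and Stockdale [OSS] recently used such an obstacle decomposition to prove a dimension-free weak-type bound for the Riesz transform.

## 2. Following a curve at bounded speed

Assume (M) from now on. The next lemma does not use the evolution equation, so it can be applied in either direction of time.

**Lemma 5.** *Let $u\in H^1(0,T;H)$ and $a\in L^2(0,T;H)$ satisfy $a(t)\in Au(t)$ for a.e. $t$. Let $\lambda>0$, and let $v_0\in D(\mathcal E)$ satisfy $u(0)-v_0\in L^1(X;K)$. Then there is $v\in H^1(0,T;H)$ with $v(0)=v_0$ such that*
$$|v'|\le\lambda,\qquad v'\cdot(u-v)=\lambda|u-v|\quad\text{a.e. in }Q,\tag{2.1}$$
$$\mathcal E(v(t))\le\mathcal E(v_0)+\int_0^t\langle a,v'\rangle\,ds\quad\text{for all }t\in[0,T].\tag{2.2}$$

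*Proof.* **Step 1: discretization.** Let $h=T/N$ and $I_j=((j-1)h,jh]$ for $1\le j\le N$. Let $\bar a_j$ be the mean of $a$ on $I_j$. Choose $\tau_j\in I_j$ with
$$a(\tau_j)\in Au(\tau_j),\qquad\|a(\tau_j)-\bar a_j\|^2\le\frac1h\int_{I_j}\|a-\bar a_j\|^2dt.$$
Put $\tau_0=0$, $u_j=u(\tau_j)$ and, for $j\geq1$, $a_j=a(\tau_j)$. As $h\to0$, the step functions with values $u_j$ and $a_j$ on $I_j$ converge strongly to $u$ and $a$ in $L^2(0,T;H)$.

Define
$$v_j=v_{j-1}+P_{h\lambda}(u_j-v_{j-1}),\qquad b_j=\frac{v_j-v_{j-1}}h,\qquad z_j=u_j-v_j.$$
For $j\ge1$ we have $z_j=(I-P_{h\lambda})(u_j-v_{j-1})$. Hence, pointwise,
$$|b_j|\le\lambda,\qquad b_j\cdot z_j=\lambda|z_j|.\tag{2.3}$$
Condition (M) for the pair $u_j,v_{j-1}$ reads
$$\mathcal E(u_j-hb_j)+\mathcal E(v_j)\le\mathcal E(u_j)+\mathcal E(v_{j-1}).$$
By induction all these energies are finite. Since $a_j\in Au_j$,
$$\mathcal E(v_j)-\mathcal E(v_{j-1})\le\mathcal E(u_j)-\mathcal E(u_j-hb_j)\le h\langle a_j,b_j\rangle.\tag{2.4}$$

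**Step 2: a uniform bound.** We have $hb_j=(u_j-u_{j-1})-(z_j-z_{j-1})$. By (2.3),
$$h|b_j|^2\le b_j\cdot(u_j-u_{j-1})-\lambda|z_j|+\lambda|z_{j-1}|.$$
Also $\|u_j-u_{j-1}\|^2\le2h\int_{\tau_{j-1}}^{\tau_j}\|u'\|^2dt$. Summing over $j$, integrating over $X$ and using Young's inequality, we get
$$\sum_jh\|b_j\|^2\le2\int_0^T\|u'\|^2dt+2\lambda\|z_0\|_{L^1(X)}.$$

**Step 3: the limit.** Let $v^h$ be the piecewise affine function with $v^h(jh)=v_j$. By Step 2, a subsequence converges weakly in $H^1(0,T;H)$ to some $v$, with $v(0)=v_0$ and $|v'|\le\lambda$. We have $v^h(t)\rightharpoonup v(t)$ for every $t$, and $\|v^h(t)-v_j\|\le C\sqrt h$ for $t\in I_j$. Summing (2.4) and using the weak lower semicontinuity of $\mathcal E$ gives (2.2).

By (2.3),
$$\lambda\sum_jh\|z_j\|_{L^1(X)}=\sum_jh\langle b_j,u_j-v_j\rangle\le\sum_jh\langle b_j,u_j\rangle-\tfrac12\|v_N\|^2+\tfrac12\|v_0\|^2.$$
The $L^1(Q)$ norm is weakly lower semicontinuous on $L^2(Q)$. Therefore
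$$\lambda\|u-v\|_1\le\int_0^T\langle v',u\rangle dt-\tfrac12\|v(T)\|^2+\tfrac12\|v_0\|^2=\int_0^T\langle v',u-v\rangle dt.$$
Since $|v'|\le\lambda$, this forces the pointwise equality in (2.1). ∎

Put $z=u-v$. We may choose representatives for which $u(x,\cdot)$ and $v(x,\cdot)$ are absolutely continuous for a.e. $x$. Then $z'=0$ and $|z|'=0$ a.e. on $\{z=0\}$. So (2.1) gives, almost everywhere,
$$v'=\lambda\frac z{|z|}\ \text{ on }\{z\ne0\},\qquad v'=u'\ \text{ on }\{z=0\},\qquad v'\cdot z'=\lambda|z|'.\tag{2.5}$$
In particular $|z|'\in L^1(Q)$, and so $z(t)\in L^1(X;K)$ for every $t$.

## 3. Estimates below and above a level

In this section $\mathcal E\ge0$, $u$ is a strong solution, and $\lambda>0$. For $r\ge0$ put
$$\Theta_\lambda(r)=\max_{0\le y\le\lambda}(2ry-y^2)=r^2-(r-\lambda)_+^2.$$

**Proposition 6.** *Let $0\le s<T$, let $v_0\in D(\mathcal E)$, and suppose that $\kappa:=\mathcal E(v_0)+\lambda\|u(s)-v_0\|_{L^1(X)}$ is finite. Then*
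$$\int_s^T\!\!\int_X\min\{|u'|,\lambda\}^2\le\lambda\int_s^T\!\!\int_X|f|+\kappa,\tag{3.1}$$
$$\int_s^T\!\!\int_X\min\{|u'|,\lambda\}^2\le\int_s^T\!\!\int_X\Theta_\lambda(|f|)+2\kappa.\tag{3.2}$$

*Proof.* Apply Lemma 5 on $[s,T]$ and put $z=u-v$. Multiply the identity $f=v'+z'+a$ by $v'$ and integrate. By (2.5) and (2.2),
$$\int_s^T\langle f,v'\rangle\ge\int_s^T\|v'\|^2+\lambda\|z(T)\|_{L^1(X)}+\mathcal E(v(T))-\kappa\ge\int_s^T\|v'\|^2-\kappa.$$
By (2.5), $\min\{|u'|,\lambda\}\le|v'|\le\lambda$. This proves (3.1). The same inequality can be written as
$$\int_s^T\|v'\|^2\le\int_s^T\!\!\int_X\big(2f\cdot v'-|v'|^2\big)+2\kappa,$$
which proves (3.2). ∎

**Proposition 7.** *Let $U(x,t)=\max_{t\le s\le T}|u(x,s)|$. There is $z\in H^1(0,T;H)$ such that the set $E=\{z\ne0\}\subset Q$ has finite measure and the following hold.*

1. *$z'=0$ a.e. outside $E$. Moreover $|z'|\ge(|u'|-\lambda)_+$ and $|z|\le2U$ a.e.*
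2. *$\lambda\iint_Et^k\le\iint_Et^k|u'|$ for every $k\ge0$.*
3. *$\int_0^T\langle z'-f,z'\rangle\,dt\le\mathcal E(u(0))$.*
4. *$\int_t^T\langle z'-f,z'\rangle\,ds+\langle z'(t)-f(t),z(t)\rangle\le0$ for a.e. $t$.*

*Proof.* Apply Lemma 5 to $u(T-\cdot)$ and $a(T-\cdot)$ with initial value $u(T)$, and reverse time again. We obtain $v$ with $v(T)=u(T)$ such that, for $z=u-v$,
$$|v'|\le\lambda,\qquad v'=-\lambda\frac z{|z|}\ \text{ on }E,\qquad v'\cdot z'=-\lambda|z|',\tag{3.3}$$
$$\mathcal E(v(t))\le\mathcal E(u(T))-\int_t^T\langle a,v'\rangle\,ds.\tag{3.4}$$
The set $E$ has finite measure because $|v'|=\lambda$ on $E$ and $v'\in L^2(Q)$.

*Assertion 1.* Only the bound on $|z|$ needs proof. Where $|v|>|u|$, (3.3) gives $v\cdot v'>0$. So if $|v(x,t)|>U(x,t)$, then $|v(x,\cdot)|$ increases on $[t,T]$. This contradicts $v(T)=u(T)$. Hence $|v|\le U$ and $|z|\le2U$.

*Assertion 2.* On $E$ we have $\lambda^2=v'\cdot(u'-z')\le\lambda|u'|+\lambda|z|'$. Therefore
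$$\lambda\chi_E\le|u'|\chi_E+|z|'\quad\text{a.e. in }Q.$$
Multiply by $t^k$ and integrate. The last term contributes at most zero, because $z(T)=0$ and $t^k$ is nondecreasing.

*Assertions 3 and 4.* By (1.2), (3.4) and (3.3),
$$\int_t^T\langle a,z'\rangle\ge\mathcal E(v(t))-\mathcal E(u(t)),\qquad\int_t^T\langle v',z'\rangle=\lambda\|z(t)\|_{L^1(X)}.$$
Since $z'-f=-a-v'$, it follows that for every $t$,
$$\int_t^T\langle z'-f,z'\rangle\le\mathcal E(u(t))-\mathcal E(v(t))-\lambda\|z(t)\|_{L^1(X)}.\tag{3.5}$$
Taking $t=0$ gives assertion 3. For a.e. $t$ we have $\mathcal E(u)-\mathcal E(v)\le\langle a,z\rangle$ and $-\lambda\|z\|_{L^1(X)}=\langle v',z\rangle$. So the right side of (3.5) is at most $\langle f-z',z\rangle$, which gives assertion 4. ∎

The next lemma converts Proposition 7 into an $L^q$ bound.

**Lemma 8.** *Let $\nu$ be a $\sigma$-finite measure and let $2\le q<\infty$. Let $w\in L^2(\nu)$ and $G\in L^q(\nu)$ be nonnegative. Suppose that for each $\lambda>0$ there is a set $E$ of finite measure with*
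$$\int(w-\lambda)_+^2\,d\nu\le\int_EG^2\,d\nu,\qquad\lambda\nu(E)\le\int_Ew\,d\nu.$$
*Then $\|w\|_{L^q(\nu)}\le2q\|G\|_{L^q(\nu)}$.*

*Proof.* For $q=2$, let $\lambda\to0$. For $q>2$, put $\theta=1-1/q$ and $\delta=q^{-1}\sqrt{2/e}$.

The second hypothesis gives $\lambda\nu(E)\le\theta\lambda\nu(E)+\int(w-\theta\lambda)_+$, that is, $\lambda\nu(E)\le q\int(w-\theta\lambda)_+$. Since $G^2\le\delta^2\lambda^2+(G^2-\delta^2\lambda^2)_+$, the first hypothesis gives
$$\int(w-\lambda)_+^2\le q\delta^2\lambda\int(w-\theta\lambda)_++\int(G^2-\delta^2\lambda^2)_+.\tag{3.6}$$
For $L<\infty$ let
$$J_L=\int_0^L\lambda^{q-3}\int(w-\lambda)_+^2\,d\nu\,d\lambda.$$
This is finite because $w\in L^2(\nu)$. A change of variables, the bound $\theta^{1-q}\le e$, and an integration by parts show that for $r\ge0$,
$$\int_0^L\lambda^{q-2}(r-\theta\lambda)_+d\lambda\le e\int_0^L\lambda^{q-2}(r-\lambda)_+d\lambda\le\frac{e(q-2)}2\int_0^L\lambda^{q-3}(r-\lambda)_+^2d\lambda.$$
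Multiplying (3.6) by $\lambda^{q-3}$ and integrating over $(0,L)$, we obtain
$$J_L\le\frac{q-2}qJ_L+\frac{2\delta^{2-q}}{q(q-2)}\int G^q.$$
Absorb the first term and let $L\to\infty$. Since $J_\infty=\frac2{q(q-1)(q-2)}\int w^q$, we get
$$\int w^q\le\frac{q(q-1)}2\,\delta^{2-q}\int G^q\le\delta^{-q}\int G^q.$$
Finally, $\delta^{-1}<2q$. ∎

## 4. Proof of Theorem 1

Replace $u$ by $u-u(0)$, $f$ by $f-a_0$, and $\mathcal E$ by
$$y\mapsto\mathcal E(u(0)+y)-\mathcal E(u(0))-\langle a_0,y\rangle.$$
This preserves (M) and the equation. So we may assume $u(0)=0$, $a_0=0$ and $\mathcal E\ge0=\mathcal E(0)$.

**The case $q\le2$.** Apply Proposition 6 with $s=0$ and $v_0=0$, so that $\kappa=0$. Then (3.1) gives (1.4). Letting $\lambda\to\infty$ in (3.2) gives (1.3) for $q=2$. For $1<q<2$, direct integration gives
$$\int_0^\infty\lambda^{q-3}\min\{r,\lambda\}^2d\lambda=\frac{2r^q}{q(2-q)},\qquad\int_0^\infty\lambda^{q-3}\Theta_\lambda(r)\,d\lambda=\frac{2r^q}{q(2-q)(q-1)}.\tag{4.1}$$
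Integrating (3.2) against $\lambda^{q-3}d\lambda$ therefore yields $\|u'\|_q^q\le(q-1)^{-1}\|f\|_q^q$.

**The case $q>2$.** By assertions 1 and 3 of Proposition 7, $\|z'\|_2^2\le\iint_Ef\cdot z'$. Hence
$$\iint_Q(|u'|-\lambda)_+^2\le\|z'\|_2^2\le\iint_E|f|^2.$$
Together with assertion 2 for $k=0$, this verifies the hypotheses of Lemma 8 with $w=|u'|$ and $G=|f|$. ∎

## 5. An estimate that does not involve the initial value

**Proposition 9.** *Assume (M), $\mu(X)<\infty$ and $\mathcal E\ge0=\mathcal E(0)$. Let $u$ be a strong solution with $u$ and $f$ bounded. Then for $1<q<\infty$,*
$$\|tu'\|_q\le c\big(\|tf\|_q+\|u\|_q\big),$$
*where $c$ depends only on $q$.*

*Proof.* **The case $q\ge2$.** Let $d\nu=t^q\,d\mu\,dt$. Fix $\lambda>0$, take $z$ and $E$ from Proposition 7, and put $y=qz/t$. Multiply assertion 4 by $qt^{q-1}$ and integrate. Since $z'$ and $y$ vanish outside $E$, we obtain
$$\int(z'-f\chi_E)\cdot(z'+y)\,d\nu\le0.$$
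This says that $z'$ lies in the ball of $L^2(\nu)$ with centre $\frac12(f\chi_E-y)$ and radius $\frac12\|f\chi_E+y\|_{L^2(\nu)}$. By the parallelogram law and assertion 1,
$$\int(|u'|-\lambda)_+^2d\nu\le\int|z'|^2d\nu\le\int_E\big(|f|^2+|y|^2\big)d\nu\le\int_E\Big(|f|+\frac{2qU}t\Big)^2d\nu.$$
Assertion 2 with $k=q$ and Lemma 8 now give
$$\|tu'\|_q\le2q\big(\|tf\|_q+2q\|U\|_q\big)<\infty.\tag{5.1}$$

It remains to bound $U$. For a.e. $x$,
$$U(t)^q\le|u(T)|^q+q\int_t^T|u|^{q-1}|u'|\,ds,\qquad T|u(T)|^q\le\int_0^T\big(|u|^q+qt|u|^{q-1}|u'|\big)dt.$$
Integrating and using Hölder's inequality,
$$\|U\|_q^q\le\|u\|_q^q+2q\|u\|_q^{q-1}\|tu'\|_q.$$
Insert this in (5.1) and absorb $\|tu'\|_q$ by Young's inequality.

**The case $q<2$.** Let $s\in(0,T)$ satisfy $a(s)\in Au(s)$, and put $v_0=P_{\lambda s}u(s)$. By (M) for the pair $u(s),0$,
$$\mathcal E(v_0)\le\mathcal E(u(s))-\mathcal E(u(s)-v_0)\le\langle a(s),v_0\rangle.$$
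So Proposition 6 applies with
$$\kappa\le\int_X\Big(|a(s)|\min\{|u(s)|,\lambda s\}+\lambda\big(|u(s)|-\lambda s\big)_+\Big)d\mu.$$
Integrate (3.2) against $\lambda^{q-3}d\lambda$. Using (4.1), and rescaling $\lambda$ in the two terms of $\kappa$, we find
$$\int_s^T\!\!\int_X|u'|^q\le c\int_s^T\!\!\int_X|f|^q+c\int_X\Big(s^{2-q}|a(s)||u(s)|^{q-1}+s^{1-q}|u(s)|^q\Big)d\mu.$$
Multiply by $qs^{q-1}$ and integrate in $s$. Since $a=f-u'$,
$$\|tu'\|_q^q\le c\Big(\|tf\|_q^q+\big(\|tf\|_q+\|tu'\|_q\big)\|u\|_q^{q-1}+\|u\|_q^q\Big).$$
The left side is finite because $u'\in L^2(Q)$ and $Q$ has finite measure. Young's inequality completes the proof. ∎

## 6. Proofs of the interior estimates

### Proof of Theorem 2

We regard the local solution as a gradient flow in a weighted space.

**Step 1: the weighted flow.** Centre the balls at the origin and set
$$X=B_{2R},\qquad\zeta(x)=\min\{1,2-|x|/R\},\qquad d\mu=\zeta^q\,dx.$$
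On $H=L^2(\mu)$ define $\mathcal E(y)=\int F(x,\nabla y)\,d\mu$ if $y\in W^{1,p}_{\rm loc}(X)$, and $\mathcal E(y)=\infty$ otherwise. This functional is convex and, by (1.5), lower semicontinuous. It satisfies $\mathcal E\ge0=\mathcal E(0)$, and (M) holds as in Example (b). Its domain is a vector space, and $b\in\partial\mathcal E(y)$ implies
$$\int b\,\phi\,d\mu=\int F_\xi(x,\nabla y)\cdot\nabla\phi\,d\mu\qquad(\phi\in D(\mathcal E)).\tag{6.1}$$

If $\phi\in D(\mathcal E)$ is bounded, then $\zeta^q\phi\in W_0^{1,p}(X)\cap L^\infty$. Testing (1.6) with this function gives
$$\int\big(u(t_2)-u(t_1)\big)\phi\,d\mu+\int_{t_1}^{t_2}\!\!\int V\cdot\nabla\phi\,d\mu\,dt=\int_{t_1}^{t_2}\!\!\int g\phi\,d\mu\,dt,\tag{6.2}$$
where $g=f-qV\cdot\nabla\zeta/\zeta$. By the choice of the weight,
$$\|g\|_{L^q(Q_2,\,d\mu\,dt)}\le\|f\|_{L^q(Q_2)}+qR^{-1}\|V\|_{L^q(Q_2)}.\tag{6.3}$$

**Step 2: approximation.** Choose $s\in(t_0-2\tau,t_0-3\tau/2)$ with $u(s)\in W^{1,p}(X)\cap L^q(X)$. Shift time so that $s=0$. Then $t_0\le2\tau$, and $t\ge\tau/2$ on $Q_1$.

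Let $u_k$ be the strong solution on $(0,t_0)$ of
$$u_k'+\partial\mathcal E(u_k)\ni g_k:=P_kg,\qquad u_k(0)=P_ku(0).$$
Testing with $(\pm u_k-k(1+t))_+$ and using (6.1) shows that $|u_k|\le k(1+t)$. So Proposition 9 applies. With norms taken in $L^q(X\times(0,t_0),d\mu\,dt)$, it gives
$$\|tu_k'\|_q\le c\big(\|tg\|_q+\|u_k\|_q\big).\tag{6.4}$$

**Step 3: convergence.** Put $y=u_k-u$. By (6.1), $u_k$ satisfies the analogue of (6.2). Let $\beta\in C^1(\mathbb R)$ be nondecreasing, with $\beta(0)=0$ and with $\beta,\beta'$ bounded. Let $B(r)=\int_0^r\beta$.

Subtract the two identities on $(t,t+h)$ and take $\phi=\beta(y_h(t))$, where $y_h$ is the Steklov average. Divide by $h$, integrate in $t$, and let $h\to0$. The limiting diffusion term is nonnegative because $F_\xi$ is monotone. Hence
$$\int B(y(t))\,d\mu\le\int B(y(0))\,d\mu+\int_0^t\!\!\int|g_k-g||\beta(y)|\,d\mu\,ds.$$
By uniform approximation, this also holds for $\beta(r)=|P_mr|^{q-1}\operatorname{sign}r$. For this choice, $|P_mr|^q\le qB(r)\le|r|^q$. So the finite number $Y=\sup_t\|P_my(t)\|_{L^q(\mu)}$ satisfies
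$$Y^q\le\|y(0)\|_{L^q(\mu)}^q+qY^{q-1}\int_0^{t_0}\|g_k-g\|_{L^q(\mu)}dt.$$
Solving for $Y$ and letting $m\to\infty$, we get
$$\sup_t\|u_k(t)-u(t)\|_{L^q(\mu)}\le\|P_ku(0)-u(0)\|_{L^q(\mu)}+q\int_0^{t_0}\|g_k-g\|_{L^q(\mu)}dt.$$
The right side tends to zero as $k\to\infty$.

On $Q_1$ we have $\zeta=1$ and $t\ge\tau/2$. So (6.4) bounds $u_k'$ in $L^q(Q_1)$, and every weak limit equals the distribution $u_t$. The estimate follows from (6.3) and (6.4). ∎

### Proof of Theorem 3

By Theorem 2, it suffices to show that $V=|\nabla u|^{p-2}\nabla u$ and $u$ belong to $L^q_{\rm loc}$. Then $\Delta_pu=u_t-f\in L^q_{\rm loc}$ as well.

**Integrability of $V$.** If $q\le p'$, there is nothing to prove. For $q>p'$ we use the theorem of Acerbi and Mingione [AM]:

> Let $p>2n/(n+2)$ and $p<r<\infty$. If $u$ is a weak solution of $u_t-\Delta_pu=\operatorname{div}(|\Phi|^{p-2}\Phi)$ and $\Phi\in L^r_{\rm loc}$, then $\nabla u\in L^r_{\rm loc}$.

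Integrating $f$ in $x_1$, we can locally write $f=\operatorname{div}G$ with $G\in L^q$. Write $G=|\Phi|^{p-2}\Phi$ and take $r=q(p-1)$. This gives $V\in L^q_{\rm loc}$.

**Integrability of $u$.** If $q\le2$, there is nothing to prove. If $p\ge2$, then $\nabla u\in L^q_{\rm loc}$ by the previous step. The spatial means of $u$ are locally bounded in time, so Poincaré's inequality on time slices gives $u\in L^q_{\rm loc}$.

Now let $p<2<q$, and suppose that $u\in L^\sigma_{\rm loc}$ for some $\sigma\in[2,q)$. This holds for $\sigma=2$. Test (1.1) with $\eta|P_mu|^{\sigma-2}P_mu$, where $0\le\eta\in C_c^\infty(\Omega_T)$. The terms containing $\eta_t$, $\nabla\eta$ or $f$ are bounded independently of $m$, because $u,V,f\in L^\sigma_{\rm loc}$. Hence, locally,
$$u\in L^\infty_tL^\sigma_x,\qquad|u|^{\sigma-2}|\nabla u|^p\in L^1.$$

The parabolic Sobolev inequality [DiB, Ch. I, §3] states that locally $L^\infty_tL^\ell_x\cap L^p_tW^{1,p}_x\subset L^{p(n+\ell)/n}$. Apply it to $|u|^{(\sigma+p-2)/p}$ with $\ell=\sigma p/(\sigma+p-2)$. It gives $u\in L^{\tilde\sigma}_{\rm loc}$, where
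$$\tilde\sigma=\sigma+p-2+\frac{p\sigma}n\ge\sigma+\Big(p-2+\frac{2p}n\Big).$$
The number in parentheses is positive because $p>2n/(n+2)$. So finitely many steps reach the exponent $q$. ∎

If $f$ is locally bounded, the proof shows that $u_t$ and $\nabla u$ lie in $L^q_{\rm loc}$ for every $q<\infty$. By Morrey's inequality, $u$ is then locally Hölder continuous in $(x,t)$, for the Euclidean metric, with every exponent less than one.

## 7. Proof of Theorem 4

Put $g=(\psi_t-\Delta_p\psi)_+$. By Theorem 3, it suffices to prove the classical Lewy–Stampacchia inequality
$$0\le u_t-\Delta_pu\le g.\tag{7.1}$$
We include the short proof by bounded penalization.

Let $\theta_k(r)=\min\{1,(1-kr)_+\}$. This function is bounded, continuous and nonincreasing. Also $g\in L^{p'}(\Omega_T)$, $\psi_t\in\mathcal V'$ and $W^{1,p}_0(\Omega)\subset L^2(\Omega)$. The existence theorem for coercive monotone parabolic equations [Lio, Ch. 2, §1] therefore gives $u_k\in\psi+\mathcal V$, with $\partial_tu_k\in\mathcal V'$, solving
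$$\partial_tu_k-\Delta_pu_k=g\,\theta_k(u_k-\psi),\qquad u_k(0)=\psi(0).$$

Where $u_k<\psi$, the right side equals $g\ge\psi_t-\Delta_p\psi$. Subtracting $\psi_t-\Delta_p\psi$ from both sides and testing with $(\psi-u_k)_+$ shows that $u_k\ge\psi$.

So $\phi=u_k$ is admissible in (1.7). Using the equation for $u_k$, and then $u_k-u\le u_k-\psi$, we get
$$\iint\big(|\nabla u_k|^{p-2}\nabla u_k-|\nabla u|^{p-2}\nabla u\big)\cdot\nabla(u_k-u)\le\iint g\,\theta_k(u_k-\psi)\,(u_k-u)\le\frac1k\iint g.$$
The standard monotonicity inequalities for the $p$-Laplacian now give $u_k-u\to0$ in $\mathcal V$. A subsequence of $g\,\theta_k(u_k-\psi)$ converges weakly in $L^{p'}$ to a function between $0$ and $g$. Passing to the limit in the equation proves (7.1). ∎

## 8. Sharpness

**The range of $q$ and the order of $C_q$.** Let $p=2$, and place the origin at an interior point of the space-time cylinder. Let $\eta$ be a smooth cutoff equal to one near the origin, and put
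$$u=\eta\,(2nt+|x|^2)\log(t^2+|x|^4).$$
Then $u_t-\Delta u$ is bounded, while $u_t$ has a logarithmic singularity. Hence $\|u_t\|_q\ge cq$ for large $q$.

So (1.3) fails for $q=\infty$, and the linear growth of $C_q$ is optimal. For the heat equation, the adjoint of $f\mapsto u_t$ is the same operator conjugated by time reversal. By duality, the strong estimate fails for $q=1$, and the order $(q-1)^{-1}$ as $q\to1$ is optimal.

**The range of $p$ in Theorem 3.** Let $1<p<2n/(n+2)$ and $\gamma=p/(2-p)$. Define
$$u=c\,(T-t)^{1/(2-p)}|x|^{-\gamma},\qquad c^{2-p}=(2-p)\gamma^{p-1}(n-\gamma).$$
Since $2\gamma<n$, this function lies in the energy class. A direct computation shows that it is a weak solution of (1.1) with $f=0$. However, $u_t\notin L^q_{\rm loc}$ when $q\ge n/\gamma$. So the threshold $2n/(n+2)$ cannot be lowered.
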